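\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\bf Proof\ \ }}
\newcommand{\finpf}{\hfill$\Box$\par\medskip}
\newcommand{\R}{{\mathbf R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title{Identifiability, singular minimizers, and the quadratic growth of perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In dimension eight and above, minimizers of perimeter can be singular, and the usual proofs of quadratic stability break down. We treat arbitrary singular sets by combining the metric notion of identifiability with a new erosion inequality. On a closed manifold of any dimension, we prove the sharp quantitative isoperimetric inequality for almost every Riemannian metric, and for every metric up to finitely many linear functionals. We also prove that every area-minimizing boundary in Euclidean space, and in particular every minimizing hypercone, is quadratically stable under interior perturbations, with a constant independent of the minimizer.
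\end{abstract}

\section{Introduction}
A stability inequality in geometry asserts that an energy grows quadratically with the distance from its minimizers. The model result is the sharp quantitative isoperimetric inequality of Fusco, Maggi and Pratelli \cite{fmp}, where the minimizers are balls. In other problems the minimizers are unknown, and need not be smooth.

The Simons cone illustrates the difficulty. It bounds the set
\[
E~=~\{(x,y)\in\R^4\times\R^4:|x|<|y|\},
\]
which minimizes the perimeter $P$ under compactly supported changes \cite{bdg}. Near the vertex, a good competitor $F$ need not be a graph over the cone, so we cannot simply expand its perimeter to second order. Nonetheless, De Philippis and Maggi \cite{dpm} proved that, with $n=8$,
\begin{equation}\label{cone}
|F\sd E|^2~\le~C R^{n+1}\big(P(F;B_R)-P(E;B_R)\big)
\qquad\mbox{whenever } F\sd E\Subset B_R .
\end{equation}
Their proof constructs explicit vector fields. It covers all but six of the minimizing Lawson cones, and Liu \cite{liu} treated the remaining six. The general theory in \cite{dpm}, like that in \cite{white,im}, requires a smooth minimizer.

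The same obstacle appears on a closed Riemannian manifold $M$ of dimension $n$. Let $I$ be the least perimeter among sets of a given volume, and let $\alpha(F)$ be the least value of $|F\sd E|$ over the minimizers $E$. We seek a constant $C$ such that all sets $F$ of that volume satisfy
\begin{equation}\label{iso}
\alpha(F)^2~\le~C\big(P(F)-I\big).
\end{equation}
Chodosh, Engelstein and Spolaor \cite{ces} showed that this inequality can fail, but that it holds for generic metrics and volumes when $n\le7$. Their restriction ensures that minimizers are smooth, and singular isoperimetric regions do occur when $n=8$ \cite{niu}. One may try to remove singularities by perturbing the data. The results of that kind known to us reach dimension eight for isoperimetric regions \cite{msn}, and eleven for area minimizers \cite{cmsw}. Recent stability results such as \cite{hl,zhang} concern explicitly known minimizers.

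We prove three results, none of which restricts the dimension or the singularities. First, every perimeter minimizer in Euclidean space is quadratically stable under interior perturbations (Theorem~\ref{plateau}). In particular, inequality (\ref{cone}) holds for every minimizing hypercone, with $C$ depending only on $n$. Secondly, every isoperimetric region in a closed manifold is quadratically stable up to finitely many linear functionals (Theorem~\ref{finite}). Thirdly, inequality (\ref{iso}) holds for almost every metric, in the sense of prevalence, and hence for a $C^\infty$-dense set of metrics (Theorem~\ref{generic}). This notion of genericity is measure-theoretic. We do not prove that the good metrics contain an open dense set, and we do not extend the result of \cite{ces} on analytic metrics.

Our approach to the isoperimetric problem comes from the work of Lewis and Tian \cite{lt} on optimization in metric spaces. They call a set {\em identifiable} if it eventually contains every sequence that approaches a given point, in position and value, with slopes tending to zero. Using the Ekeland principle, they replace arbitrary points by ``shadows'' in such a set, and deduce that quadratic growth is decided there. For smooth minimizers of perimeter, a closely related device is the selection principle \cite{cl,afm}. Around a singular minimizer, small slope identifies less: the boundary is a graph away from the singular set, and its tubular neighborhoods have small volume. We show that these two properties suffice.

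The additional ingredient is an inequality for erosion (Theorem~\ref{erosion}). If a set minimizes perimeter among its supersets, then removing a boundary layer of convex thickness makes it a strict minimizer, with a gain proportional to volume. The proof uses three classical devices: approximation of sets by tall graphs, as in \cite{ilmanen}, envelopes of balls of variable radius \cite{caffarelli}, and a two-point second variation argument \cite{frankel}. It needs no information about tangent cones.

The paper has two parts. Part~\ref{part1} concerns identifiability. Section~\ref{sec:critical} describes critical sequences for the perimeter, and Section~\ref{sec:shadows} shows that any failure of quadratic growth is witnessed by such a sequence, which we then linearize away from the singular set.

Part~\ref{part2} deals with the singularities. Section~\ref{sec:erosion} proves the erosion inequality, and Section~\ref{sec:plateau} applies it to the Plateau problem, where it suffices on its own. Section~\ref{sec:singular} combines erosion with identifiability to show that the linearization loses no volume at the singular set. Section~\ref{sec:generic} concludes with the result for almost every metric.

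\part{Identifiability for the perimeter}\label{part1}

\section{Critical sequences of sets}\label{sec:critical}
Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n\ge2$. We follow \cite{maggi} for sets of finite perimeter. Such a set $F$ has volume $|F|$, perimeter $P(F)$, perimeter measure $\sigma_F$ and outer normal $\nu_F$. We always choose a representative whose boundary $\partial F$ is the support of $\sigma_F$. We use freely compactness, lower semicontinuity, the coarea formula, and the submodular inequality
\begin{equation}\label{submodular}
P(F\cup G)+P(F\cap G)~\le~P(F)+P(G).
\end{equation}
For a vector field $Y$ we write $\dv_F Y=\dv Y-\ip{\nabla_{\nu_F}Y}{\nu_F}$. The set $F$ has {\em mean curvature} $H_F$ if $\int\dv_FY\,d\sigma_F=\int H_F\ip{Y}{\nu_F}\,d\sigma_F$ for all smooth $Y$. The letters $c$ and $C$ denote positive constants that may change from line to line.

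Fix a volume $v\in(0,|M|)$. The sets of volume $v$, modulo null sets, form a complete metric space $X$ under the distance $|F\sd G|$. On $X$ the perimeter is lower semicontinuous and attains its minimum. Its minimizers are the {\em isoperimetric regions}. We quote their standard regularity theory \cite{morgan}, \cite[Part III]{maggi}.

\begin{thm}[Regularity]\label{regularity}
Any isoperimetric region $E$ has the following properties.
\begin{enumerate}
\item[{\rm(a)}] For some constant $\Lambda$, all sets $G\subset M$ satisfy $P(E)\le P(G)+\Lambda|G\sd E|$.
\item[{\rm(b)}] We may take $E$ open. Its boundary is the disjoint union of a smooth hypersurface $\Sigma$ of constant mean curvature $\lambda$ and a compact set $Z$. The set $Z$ is empty if $n\le7$, and otherwise has Hausdorff dimension at most $n-8$.
\item[{\rm(c)}] Given points $x_j\in M$ and radii $R_j\to0$, the dilations of $E$ by $1/R_j$ in normal coordinates at $x_j$ converge, along a subsequence, to a perimeter minimizer in $\R^n$. Its singular set is closed, has dimension at most $n-8$, and contains all limit points of the dilations of $Z$.
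\end{enumerate}
\end{thm}

\noindent
Except in Sections \ref{sec:erosion} and \ref{sec:plateau}, the symbols $E,\Sigma,Z,\lambda$ keep this meaning. We now specialize the terminology of \cite{lt}.

\begin{defn}
{\rm The {\em slope} of the perimeter at a set $F\in X$ of finite perimeter is
\[
|\nabla P|(F)~=~\limsup_{G\to F\ {\rm in}\ X,\ G\ne F}\frac{\big(P(F)-P(G)\big)^+}{|F\sd G|}.
\]
A sequence $F_j\to E$ in $X$ is {\em critical} if $P(F_j)\to P(E)$ and $|\nabla P|(F_j)\to0$. A subset of $X$ is {\em identifiable} at $E$ if every critical sequence eventually lies in it.}
\end{defn}

\begin{lem}[Slope and mean curvature]\label{slope}
If $|\nabla P|(F)\le\epsilon<\infty$, then $F$ has a mean curvature satisfying $|H_F-\lambda_F|\le\epsilon$ for some constant $\lambda_F$.
\end{lem}

\pf
Fix a smooth field $Y_0$ with nonzero flux $\int\ip{Y_0}{\nu_F}\,d\sigma_F$, and consider any smooth field $Y$ with zero flux. Flow $F$ along $Y$ for time $s$. By the implicit function theorem, we can restore the volume by then flowing along $Y_0$ for a time $O(s^2)$. The resulting sets $F_s\in X$ satisfy
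\begin{eqnarray*}
P(F_s)&=&P(F)+s\int\dv_FY\,d\sigma_F+o(s),\\
|F_s\sd F|&\le&|s|\int|\ip{Y}{\nu_F}|\,d\sigma_F+o(s).
\end{eqnarray*}
Using both signs of $s$ shows $|\int\dv_FY\,d\sigma_F|\le\epsilon\int|\ip{Y}{\nu_F}|\,d\sigma_F$. The Hahn--Banach theorem in $L^1(\sigma_F)$ now gives a function $\theta$, with $|\theta|\le\epsilon$, such that the functional
\[
Y~\mapsto~\int\big(\dv_FY-\theta\ip{Y}{\nu_F}\big)\,d\sigma_F
\]
vanishes whenever the flux does. This functional is therefore a multiple of the flux.
\finpf

\begin{prop}[Identification]\label{identification}
There is a constant $C$ such that every critical sequence $(F_j)$ for $E$ has the following properties.
\begin{enumerate}
\item[{\rm(a)}] For all large $j$ we have $|\{\dist(\cdot,\partial F_j)\le s\}|\le Cs$ for every $s>0$.
\item[{\rm(b)}] Each point outside $\partial E$ has a neighborhood in which $F_j$ eventually coincides with $E$. Each point of $\Sigma$ has a neighborhood in which $F_j$ is eventually the region below the normal graph over $\Sigma$ of a function $u_j$. Locally, these functions lie in $W^{2,p}$ for all finite $p$ and tend to zero in $C^1$.
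\end{enumerate}
\end{prop}

\pf
By Reshetnyak's continuity theorem, the boundaries $\partial F_j$ converge as varifolds to $\partial E$, with multiplicity one. Testing Lemma~\ref{slope} with one field of nonzero flux through $\partial E$ shows $\lambda_{F_j}\to\lambda$, so eventually $|H_{F_j}|\le|\lambda|+1$. The monotonicity formula \cite{allard} then gives $\sigma_{F_j}(B_s(x))\ge cs^{n-1}$ for all $x\in\partial F_j$ and $s\le1$.

A maximal $s$-separated subset of $\partial F_j$ therefore has at most $Cs^{1-n}$ points, which proves (a). The same lower bound shows that $\partial F_j$ eventually avoids any compact set disjoint from $\partial E$. Near a point of $\Sigma$, Allard's regularity theorem \cite{allard} represents $\partial F_j$ as a graph, bounded in $C^{1,1/2}$ and tending to zero. Since $F_j\to E$, the set $F_j$ lies on the same side as $E$. The bound on the mean curvature gives $W^{2,p}$ regularity \cite{gt}.
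\finpf

\noindent
Thus the sets that satisfy the tube estimate (a), and are graphs over a given compact part of $\Sigma$, form an identifiable set. The constant sequence is critical, so $E$ also satisfies the tube estimate.

\section{Shadows and quadratic growth}\label{sec:shadows}
We give a name to the sequences along which quadratic growth fails.

\begin{defn}
{\rm A sequence $F_j\to E$ in $X$, with distances $d_j=|F_j\sd E|>0$, is {\em degenerate} if $P(F_j)-P(E)=o(d_j^2)$. If also $|\nabla P|(F_j)=O(d_j)$, we call it a {\em shadow sequence}.}
\end{defn}

\noindent
Shadow sequences are critical. We construct them by the argument of \cite[Theorem 4.2 and Corollary 4.4]{lt}, except that we let the Ekeland parameter shrink with the distance.

\begin{prop}[Existence of shadows]\label{shadows}
For any degenerate sequence $(G_j)$ there is a shadow sequence $(F_j)$ satisfying $|F_j\sd G_j|=o(|G_j\sd E|)$.
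\end{prop}

\pf
Let $\epsilon_j=|G_j\sd E|$. The Ekeland principle \cite{ekeland} on the complete space $X$ gives sets $F_j$ satisfying
\[
P(F_j)+\epsilon_j|F_j\sd G_j|~\le~P(G_j)\qquad\mbox{and}\qquad|\nabla P|(F_j)~\le~\epsilon_j .
\]
Since $P(F_j)\ge P(E)$ and $P(G_j)-P(E)=o(\epsilon_j^2)$, we obtain $|F_j\sd G_j|=o(\epsilon_j)$. Hence $|F_j\sd E|/\epsilon_j\to1$, and the result follows after discarding finitely many terms.
\finpf

\begin{prop}[Linearization]\label{linearization}
Any shadow sequence has a subsequence along which the functions $u_j/d_j$ converge in $C^1_{\rm loc}(\Sigma)$ to a function $u$, and the probability measures with densities $d_j^{-1}1_{F_j\sd E}$ converge weakly to a probability measure $\mu$ on $M$. On the open set $M\setminus Z$, we have $\mu=|u|\sigma_E$, and the signed measures with densities $d_j^{-1}(1_{F_j}-1_E)$ converge to $u\sigma_E$.
\end{prop}

\pf
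Work in small discs $D'\Subset D\Subset\Sigma$, and fix $p>n$. Subtracting the mean curvature equations for $F_j$ and $E$, and using Lemma~\ref{slope}, gives linear elliptic equations
\[
L_ju_j~=~\lambda_{F_j}-\lambda+O(d_j).
\]
The leading coefficients of $L_j$ converge uniformly to those of $-\Delta_\Sigma$, and the other coefficients are uniformly bounded. Since $\|u_j\|_{L^1(D)}\le Cd_j$, interior estimates give
\[
\|u_j\|_{W^{2,p}(D')}~\le~C\big(d_j+|\lambda_{F_j}-\lambda|\big).
\]
Suppose $|\lambda_{F_j}-\lambda|/d_j\to\infty$ along a subsequence. Then the functions $u_j/(\lambda_{F_j}-\lambda)$ tend weakly to zero in $W^{2,p}(D')$, while their images under $L_j$ tend to one, which is impossible. Hence $u_j/d_j$ is bounded in $W^{2,p}(D')$. A diagonal argument gives the limit $u$, and compactness of $M$ gives $\mu$. The remaining claims follow from Proposition~\ref{identification}(b), by integrating along the normals to $\Sigma$.
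\finpf

This result leaves open the possibility that $\mu$ is carried by $Z$, in which case $u=0$ tells us nothing. To exclude it we shall use competitors that violate the volume constraint, so we need a lower bound for the Lagrangian
\[
J(G)~=~P(G)-\lambda|G| .
\]

\begin{prop}[Lower quadratic bound]\label{lower}
There is a constant $\kappa>0$ such that all sets $G\subset M$ satisfy $J(G)\ge J(E)-\kappa|G\sd E|^2$.
\end{prop}

\pf
Since $J$ is bounded below, we may suppose that $d=|G\sd E|$ is small. We may also suppose $J(G)\le J(E)$, so $P(G)\le P(E)+|\lambda|d$. Fix a ball centered on $\Sigma$ in which the signed distance to $\partial E$ is smooth, with gradient $N$ extending $\nu_E$. Choose a smooth function $\chi\colon M\to[0,1]$ supported in this ball, and a smooth field $Y$ supported in $\{\chi=1\}$ with $\int_E\dv Y=1$.

Apply Theorem~\ref{regularity}(a) to the set that agrees with $G$ on $\{\chi<\tau\}$ and with $E$ elsewhere. For almost all $\tau\in(0,1)$ we obtain
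\[
\sigma_E\{\chi<\tau\}~\le~\sigma_G\{\chi<\tau\}+{\mathcal H}^{n-1}\big(\{\chi=\tau\}\cap(G\sd E)\big)+\Lambda d .
\]
Integrating over $\tau$ gives $\int(1-\chi)\,d\sigma_E\le\int(1-\chi)\,d\sigma_G+Cd$. The divergence theorem gives $\int\chi\ip{N}{\nu_G}\,d\sigma_G=\int\chi\,d\sigma_E+O(d)$. Together these imply
\[
\frac12\int\chi|\nu_G-N|^2\,d\sigma_G~\le~P(G)-P(E)+Cd~\le~Cd .
\]

Taylor expansion on the unit sphere around $N$ gives a smooth field $W$, supported in $\spt Y$, such that all unit vectors $\nu$ satisfy
\[
\dv Y-\ip{\nabla_\nu Y}{\nu}-\lambda\ip{Y}{\nu}~=~\ip{W}{\nu}+O\big(\chi|\nu-N|^2\big).
\]
Integrating over $\partial E$ shows $\int_E\dv W=0$. Integrating against $\sigma_G$ then shows that the first variation of $J$ at $G$ along $Y$ is $\int_G\dv W+O(d)=O(d)$. Flowing $G$ along $Y$ for a suitable time $s=O(d)$ produces a set $G_s\in X$, so
\[
J(E)~\le~J(G_s)~\le~J(G)+C|s|d+Cs^2~\le~J(G)+Cd^2 .
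\]
\finpf

\part{Quadratic growth at singular minimizers}\label{part2}

\section{Erosion}\label{sec:erosion}
For a smooth function $w$ on $M$, define the continuous function
\[
\cL w(x)~=~\min\big\{\Delta w(x)-\nabla^2w(x)(z,z):z\in T_xM,\ |z|\le1\big\}.
\]
This is the least trace of the Hessian of $w$ over hyperplanes in $T_xM\times\R$. The operator $\cL$ is positively homogeneous and superadditive.

To motivate it, move a smooth minimal boundary in $\R^n$ inward by a distance $tw$, where $w\ge0$. To first order in $t$, its mean curvature becomes $t(\Delta_\Sigma w+|A|^2w)$, where $A$ is the second fundamental form. This quantity is at least $t\cL w$. The term $|A|^2$, which we cannot control near a singularity, has a favorable sign. We shall turn this observation into a comparison of perimeters by passing to graphs, for which area is a convex functional.

For a function $U$ on $M$, write
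\[
{\mathcal A}(U)=\int_M\sqrt{1+|\nabla U|^2}\qquad\mbox{and}\qquad H(U)=-\dv\frac{\nabla U}{\sqrt{1+|\nabla U|^2}} .
\]
Thus $H(U)$ is the mean curvature of the region below the graph of $U$ in $M\times\R$. The next result is standard, and its gradient estimate follows \cite{korevaar,spruck}.

\begin{lem}[Prescribed mean curvature]\label{graphs}
Consider a smooth function $f(x,s)$ on $M\times\R$ with $\partial_sf<0$, and with $f(\cdot,-R)>0>f(\cdot,R)$ for some $R>0$. Then the equation $H(U)=f(x,U)$ has a smooth solution on $M$.
\end{lem}

\pf
We use the continuity method with right-hand sides $f_\tau=\tau f-(1-\tau)s$, starting from $U=0$ at $\tau=0$. The linearized operator is invertible because $\partial_sf_\tau<0$, and the maximum principle gives $|U|\le R$. By quasilinear elliptic theory \cite{gt}, only a gradient bound remains to be proved.

On the graph $\Gamma$, with upward normal $\nu$, let $\Theta=\ip{\nu}{\partial_s}=(1+|\nabla U|^2)^{-1/2}$. Since $\partial_s$ is a Killing field,
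\[
\Delta_\Gamma\Theta~=~-\big(|A|^2+{\rm Ric}(\nu,\nu)\big)\Theta+(1-\Theta^2)\partial_sf_\tau-\Theta\ip{\nabla_xf_\tau}{\nu}~\le~C\Theta .
\]
The height $s$ satisfies $|\nabla_\Gamma s|^2=1-\Theta^2$ and $|\Delta_\Gamma s|\le C$. For $K>0$, at a minimizer of $\log\Theta-Ks$ we therefore have $0\le C-K^2(1-\Theta^2)+CK$. For large $K$ this forces $\Theta\ge\frac12$ at that point, and hence $\Theta\ge\frac12e^{-2KR}$ everywhere.
\finpf

Fix $\rho_0\in(0,1)$ smaller than the injectivity radius. A {\em radius function} is a smooth function $\rho\colon M\to(0,\rho_0]$ with $|\nabla\rho|\le\frac12$. Fix also $c_M\ge0$ such that the sectional curvatures of $M\times\R$ are at least $-c_M/n$, taking $c_M=0$ if $M$ is flat. Given a continuous function $h$ on $M$, define continuous functions $b$ and $h_\rho$ by
\begin{equation}\label{hrho}
b(x)=\min_{\overline B_{\rho(x)}(x)}h+\cL\rho(x)-c_M\rho(x)-\frac{|\nabla\rho(x)|^4}{\rho(x)},
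\qquad h_\rho=b-2|\nabla\rho|\,|b| .
\end{equation}

\begin{lem}[Eroding a graph]\label{rolling}
Consider a radius function $\rho$, a number $T\ge2$, and a smooth function $U$ satisfying $H(U)\ge h$ wherever $U\le2T$. Then the function
\[
V(x)~=~\min\big\{U\big(\exp_x(\rho(x)z)\big)-\rho(x)z_0~:~(z,z_0)\in T_xM\times\R,\ |z|^2+z_0^2\le1\big\}
\]
is Lipschitz, and satisfies $H(V)\ge h_\rho$ in the sense of distributions on $\{V<T+1\}$.
\end{lem}

\pf
In a local orthonormal frame, $V$ is the minimum of a family of functions bounded in $C^2$. It is therefore Lipschitz and semiconcave, and has a second-order expansion almost everywhere. It suffices to prove the inequality at the points having such an expansion. Indeed, the mollifications of $V$ in a chart have mean curvatures that are uniformly bounded below and converge almost everywhere to the pointwise value of $H(V)$, so Fatou's lemma gives the distributional inequality.

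Fix such a point $x$ with $V(x)<T+1$, and let $\Gamma'$ be the graph of a smooth function touching $V$ from below at $x$. The second derivatives of this function at $x$ can be arbitrarily close to those of $V$. It is thus enough to show that the mean curvature $H'$ of $\Gamma'$ at $p=(x,V(x))$ is at least $h_\rho(x)$.

Let $\Gamma$ be the graph of $U$, and regard $\rho$ as a function on $M\times\R$. By definition, $V(x')$ is the greatest height at which a ball of radius $\rho(x')$ centered over $x'$ lies below $\Gamma$. Hence
\begin{equation}\label{twopoint}
\dist(p',q')~\ge~\rho(p')\qquad\mbox{for all $p'\in\Gamma'$ near $p$ and all $q'\in\Gamma$},
\end{equation}
with equality for $p'=p$ and some point $q=(y,U(y))$. We have $\dist(x,y)\le\rho(x)$ and $U(y)\le V(x)+1\le2T$, so the mean curvature of $\Gamma$ at $q$ is at least $h(y)$.

Let $e$ be the unit tangent of the shortest geodesic from $p$ to $q$, and identify tangent spaces along it by parallel transport. The first-order conditions in (\ref{twopoint}) show that $e$ is the upward normal to $\Gamma$ at $q$, and that $e+\nabla\rho$ is normal to $\Gamma'$ at $p$. The latter vector also points upward, because $\nabla\rho$ is horizontal.

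Choose an orthonormal basis $e_1,\dots,e_n$ of $T_p\Gamma'$ with $e_2,\dots,e_n$ orthogonal to $e$. Then $T_q\Gamma=e^\perp$ has an orthonormal basis $\bar e_1,\dots,\bar e_n$ with $\bar e_i=e_i$ for $i\ge2$ and
\[
e_1=\cos\theta\,\bar e_1+\sin\theta\,e,\qquad\cos\theta\ge0,\qquad|\sin\theta|=|\ip{\nabla\rho}{e_1}|\le|\nabla\rho| .
\]
Let $p_i(\cdot)$ and $q_i(\cdot)$ be the geodesics of $\Gamma'$ and $\Gamma$ leaving $p$ and $q$ with velocities $e_i$ and $\bar e_i$. Join $p_i(\tau)$ to $q_i(\tau)$ by a variation of our geodesic whose variation field interpolates linearly between $e_i$ and $\bar e_i$, and denote the length by $\ell_i(\tau)$. At $\tau=0$, the second variation formula gives
\begin{eqnarray*}
\sum_i\ell_i''&\le&\frac{(1-\cos\theta)^2}{\rho}+c_M\rho+\Big\langle e,\sum_iq_i''\Big\rangle-\Big\langle e,\sum_ip_i''\Big\rangle,\\
\sum_i(\rho\circ p_i)''&\ge&\cL\rho+\Big\langle\nabla\rho,\sum_ip_i''\Big\rangle .
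\end{eqnarray*}
By (\ref{twopoint}), each function $\ell_i-\rho\circ p_i$ has a local minimum at zero. Each sum of accelerations equals minus the mean curvature times the upward normal. Since $1-\cos\theta\le\sin^2\theta$, we deduce
\[
|e+\nabla\rho|\,H'~\ge~h(y)+\cL\rho-c_M\rho-\frac{|\nabla\rho|^4}{\rho}~\ge~b(x).
\]
Finally, $|e+\nabla\rho|^{-1}$ differs from one by at most $2|\nabla\rho|$, so $H'\ge h_\rho(x)$.
\finpf

For an open set $E$, we define the eroded set
\[
E_\rho~=~\{x:\dist(x,M\setminus E)>\rho(x)\}.
\]

\begin{thm}[Erosion]\label{erosion}
Consider an open set $E\subset M$ of finite perimeter and a smooth function $h$ such that
\begin{equation}\label{onesided}
P(E)~\le~P(F)-\int_{F\setminus E}h\qquad\mbox{for all }F\supset E .
\end{equation}
Then for any radius function $\rho$ and any set $F\supset E$ of finite perimeter, there is a set $G$ satisfying
\[
E_\rho\subset G\subset E\qquad\mbox{and}\qquad P(G)~\le~P(F)-\int_{F\setminus G}h_\rho .
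\]
\end{thm}

\pf
We may assume that (\ref{onesided}) is strict whenever $|F\setminus E|>0$. Otherwise we replace $h$ by $h-\eta$ for constants $\eta\downarrow0$, and take a limit of the resulting sets $G$, whose perimeters are bounded.

By mollification, for $T=2,3,\ldots$ there are smooth functions $\psi_T,\varphi_T\colon M\to[0,1]$ converging almost everywhere to $1_E$ and $1_F$, with $\int|\nabla\psi_T|\to P(E)$ and $\int|\nabla\varphi_T|\to P(F)$, and with $\psi_T\to1$ uniformly on compact subsets of $E$.

We first approximate $E$ by a graph. Given $T$, choose a smooth function $\beta>0$ on $\R$ satisfying
\[
\beta'<0,\qquad\int_0^\infty\beta\le1,\qquad\beta(-1)>\max_M\big(|h|+|H(T\psi_T)|\big).
\]
Choose also a smooth nondecreasing unbounded function $\gamma$ vanishing on $(-\infty,2T]$. Lemma~\ref{graphs} provides a smooth solution $U=U_T$ of
\[
H(U)~=~h+\beta(U-T\psi_T)-\gamma(U).
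\]
Clearly $H(U)\ge h$ wherever $U\le2T$. Furthermore,
\begin{equation}\label{obstacle}
U~\ge~T\psi_T-1,
\end{equation}
since otherwise, at a minimizer of $U-T\psi_T$, we would have $H(T\psi_T)\ge H(U)\ge h+\beta(-1)$.

Let $\hat\beta(s)=\int_s^\infty\beta$ and $\hat\gamma(s)=\int_0^s\gamma$. Both functions are convex and nonnegative, so $U$ minimizes the convex functional
\[
{\mathcal A}(U)+\int_M\big(-hU+\hat\beta(U-T\psi_T)+\hat\gamma(U)\big)
\]
among Lipschitz functions. Compare $U$ with $\bar U=T\psi_T+(U-T)^+$, noting $\hat\beta(\bar U-T\psi_T)\le1$ and $\hat\gamma(\bar U)\le\hat\gamma(U)$. Using $|z|\le\sqrt{1+|z|^2}\le1+|z|$, we find that the function $\xi_T=\min\{U/T,1\}$ satisfies
\[
\int\big(|\nabla\xi_T|-h\xi_T\big)~\le~\int\big(|\nabla\psi_T|-h\psi_T\big)+\frac{2|M|}{T}.
\]
By (\ref{obstacle}), a subsequence converges in $L^1$ to a function $\xi$ with $1_E\le\xi\le1$ and $|D\xi|(M)-\int h\xi\le P(E)-\int_Eh$. The coarea formula and the strictness of (\ref{onesided}) force $\xi=1_E$.

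We next erode the graph. Let $V_T$ be the function given by Lemma~\ref{rolling}, and set $\zeta_T=\min\{V_T/T,\varphi_T\}$. The nonnegative Lipschitz function
\[
\phi~=~(T\varphi_T-V_T)^+~=~T(\varphi_T-\zeta_T)
\]
is supported in $\{V_T\le T\}$, so it is an admissible test function in that lemma. Convexity of the area integrand on $\{\phi>0\}$ gives
\[
{\mathcal A}(T\varphi_T)-{\mathcal A}(T\zeta_T)~\ge~\int\frac{\ip{\nabla V_T}{\nabla\phi}}{\sqrt{1+|\nabla V_T|^2}}~\ge~\int h_\rho\,\phi .
\]
Dividing by $T$, we obtain
\begin{equation}\label{zeta}
\int\big(|\nabla\zeta_T|-h_\rho\zeta_T\big)~\le~\int\big(|\nabla\varphi_T|-h_\rho\varphi_T\big)+\frac{|M|}{T}.
\end{equation}

It remains to take limits. From (\ref{obstacle}) and the definition of $V_T$,
\[
T\min_{\overline B_{\rho(x)}(x)}\psi_T-2~\le~V_T(x)~\le~U_T(x).
\]
Thus $-2/T\le\zeta_T\le\xi_T$, and $\zeta_T\to1$ almost everywhere on $E_\rho$. By (\ref{zeta}), a further subsequence converges in $L^1$ to a function $\zeta$ satisfying $1_{E_\rho}\le\zeta\le1_E$ and
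\[
|D\zeta|(M)-\int h_\rho\zeta~\le~P(F)-\int_Fh_\rho .
\]
By the coarea formula, some level set $G=\{\zeta>\tau\}$ with $0<\tau<1$ has the required properties.
\finpf

\section{The Plateau problem}\label{sec:plateau}
A set $E$ of finite perimeter in an open set $\Omega\subset\R^n$ {\em minimizes perimeter} there if $P(E;\Omega)\le P(F;\Omega)$ whenever $F\sd E\Subset\Omega$.

\begin{thm}[Quadratic growth for minimizing boundaries]\label{plateau}
For any bounded open set $\Omega\subset\R^n$ and compact set $K\subset\Omega$, there is a constant $C$, depending only on $K$ and $\Omega$, with the following property. If $E$ minimizes perimeter in $\Omega$, then
\[
|F\sd E|^2~\le~C\big(P(F;\Omega)-P(E;\Omega)\big)\qquad\mbox{whenever }F\sd E\subset K .
\]
\end{thm}

\pf
Regard $\Omega$ as a subset of a large flat torus $M$, and choose a smooth open set $D$ with $K\subset D\Subset\Omega$. Choose a smooth function $w\ge0$, compactly supported in $D$ and equal to $|x|^2$ near $K$. Then $\cL w=2(n-1)$ on $K$. Like any smooth nonnegative function on $M$, it satisfies $|\nabla w|^2\le Cw$. By the density estimates for minimizers \cite[Chapter 16]{maggi}, we may take $E$ open, and
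\begin{equation}\label{tube}
|\{x\in\spt w:\dist(x,\partial E)\le s\}|~\le~Cs\qquad\mbox{for all }s>0 .
\end{equation}
Here and below, constants are independent of $E$ and $F$.

We first verify (\ref{onesided}) for the set $E'=E\cap D$. Extend the normal $\nu_D$ to a smooth field on $M$ of length at most one, with divergence bounded in absolute value by $\Lambda$. For any set $G\supset E'$, the divergence theorem gives $P(D)\le P(G\cup D)+\Lambda|G\setminus D|$, so by (\ref{submodular}),
\[
P(G\cap D)~\le~P(G)+\Lambda|G\setminus D| .
\]
Submodularity in $\Omega$ for the sets $G\cap D$ and $E$, together with the minimality of $E$, gives $P(E')\le P(G\cap D)$. Hence $E'$ satisfies (\ref{onesided}) for any smooth $h\le0$ with $h\le-\Lambda$ outside $D$. Fix such a function $h$ that vanishes near $\spt w$.

Let $\rho=tw+\tau$, where $0<\tau<t\le t_0$ and $t_0$ is a small constant. Formula (\ref{hrho}) shows that $h_\rho$ is uniformly bounded, and that $h_\rho\ge t\cL w-Ct^2$ on $\spt w$. In particular, $h_\rho\ge t$ on $K$ and $h_\rho\ge-Ct$ on $\spt w$. We may suppose that $F$ has finite perimeter in $\Omega$. Theorem~\ref{erosion}, applied to $E'$ and $F'=(F\cup E)\cap D$, gives sets $G_\tau$ with $E'_\rho\subset G_\tau\subset E'$ and
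\[
P(F')-P(G_\tau)~\ge~t|F\setminus E|-Ct\,|(E'\setminus G_\tau)\cap\spt w|-C|(E'\setminus G_\tau)\setminus\spt w| .
\]
The middle term is at least $-Ct^2$, by (\ref{tube}). The last term tends to zero with $\tau$, because $E'$ is open. Along a sequence $\tau\downarrow0$, the sets $G_\tau$ converge to a set $G$ that agrees with $E'$ outside $\spt w$, so minimality gives $P(G)\ge P(E')$. We conclude
\[
P(F\cup E;\Omega)-P(E;\Omega)~=~P(F')-P(E')~\ge~t|F\setminus E|-Ct^2 .
\]

The same argument for the complements gives
\[
P(F\cap E;\Omega)-P(E;\Omega)~\ge~t|E\setminus F|-Ct^2 .
\]
Adding and using submodularity,
\[
P(F;\Omega)-P(E;\Omega)~\ge~t|F\sd E|-Ct^2\qquad\mbox{for all }t\in(0,t_0].
\]
Since $|F\sd E|\le|K|$, we may take $t$ to be a small fixed multiple of $|F\sd E|$.
\finpf

\begin{cor}[Minimizing cones]
If $E$ minimizes perimeter in a ball $B_{2R}\subset\R^n$, then inequality {\rm(\ref{cone})} holds with a constant depending only on $n$. In particular, it holds for all $R$ when $\partial E$ is any area-minimizing hypercone.
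\end{cor}

\pf
Apply Theorem~\ref{plateau} with $K=\overline B_1$ and $\Omega=B_2$, and rescale.
\finpf

\noindent
The exponent two cannot be lowered. A smooth displacement of size $t$, supported on the regular part of $\partial E$, produces a symmetric difference of order $t$ and changes the perimeter by $O(t^2)$. Volume-preserving displacements show the same for inequality (\ref{iso}).

\section{Shadows near the singular set}\label{sec:singular}
We return to an isoperimetric region $E$ in a closed manifold. Two features of the preceding proof are now missing. No function satisfies $\cL w>0$ throughout $M$, and $E$ need not minimize the Lagrangian $J$. The smallness of $Z$ deals with the first difficulty, and identifiability with the second.

\begin{lem}[Barriers]\label{barrier}
For every $Q>0$ there is a smooth function $w\colon M\to(0,1]$ with $|\nabla w|\le1$ and $\cL w\ge-1$ on $M$, and with $\cL w\ge Q$ on $Z$.
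\end{lem}

\pf
We may suppose that $Z$ is nonempty, so $n\ge8$. We begin with a standard covering argument. For some $\delta>0$, the part of $Z$ in any closed ball of radius $R\le\delta$ can be covered by finitely many balls whose radii satisfy
\[
\delta R\le R_i\le R/2\qquad\mbox{and}\qquad\sum_iR_i^{n-6}\le R^{n-6}.
\]
Otherwise, apply Theorem~\ref{regularity}(c) to a sequence of counterexamples with $\delta\to0$. In the closed unit ball, the singular set of the limit is compact and ${\mathcal H}^{n-6}$-null. It therefore has a finite cover by open balls with $\sum_iR_i^{n-6}$ as small as we please. This cover eventually serves for the dilated counterexamples, a contradiction.

Given $r\le R$, repeat this subdivision on each ball until its radius first drops below $r/2$. The final radii are at least $\delta r/2$, so there are at most $(2R/\delta r)^{n-6}$ balls, and each contains at most one point of any $r$-separated set. Now let $\{x_i\}$ be a maximal $r$-separated subset of $Z$, for small $r>0$. Since $M$ is compact, any ball of any radius $R\ge r$ contains at most $C(R/r)^{n-6}$ of these points. Set $a=n-5$ and $r_i=\dist(\cdot,x_i)$. Summing over dyadic annuli gives
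\begin{equation}\label{dyadic}
\sum_i\Big(\frac{r}{r+r_i}\Big)^a~\le~C\qquad\mbox{on }M,
\end{equation}
with $C$ independent of $r$.

Choose $r_*$ smaller than the injectivity radius, and so small that $\nabla^2(r_i^2/2)\ge\frac{n-2}{n-1}g$ wherever $r_i\le r_*$. In that region, the function $\phi_i=-(r^2+r_i^2)^{-a/2}$ has Hessian
\[
a(r^2+r_i^2)^{-a/2-1}\Big(\nabla^2\frac{r_i^2}{2}-(a+2)\frac{r_i^2}{r^2+r_i^2}\,dr_i\otimes dr_i\Big).
\]
Since $(n-2)-(a+2)=1$, we deduce $\cL\phi_i\ge a(r^2+r_i^2)^{-a/2-1}$ there. Fix a smooth cutoff $\chi$ equal to one on $[0,r_*/2]$ and to zero on $[r_*,\infty)$, and define
\[
\Phi~=~r^{a+1}\sum_i\chi(r_i)\phi_i .
\]
Inequality (\ref{dyadic}) gives $|\Phi|\le Cr$ and $|\nabla\Phi|\le C$. The sum has at most $Cr^{1-a}$ terms, each satisfying $\cL(\chi(r_i)\phi_i)\ge-C$, so $\cL\Phi\ge-Cr^2$ on $M$. At any point of $Z$ some $r_i$ is at most $r$, so there $\cL\Phi\ge c/r-Cr^2$. The function $w=(1+\Phi)/C'$, with $C'$ a large constant and $r$ sufficiently small, has the required properties.
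\finpf

\begin{thm}[No concentration]\label{noconcentration}
In Proposition~\ref{linearization} we have $\mu(Z)=0$, and consequently $\int_\Sigma|u|\,d\sigma_E=1$.
\end{thm}

\pf
Fix $Q>0$ and the function $w$ from Lemma~\ref{barrier}. Constants in this proof are independent of $Q$ and $j$, although how large $j$ must be depends on $w$. Write $F=F_j$ and $d=d_j$, and define
\[
D=(F\sd E)\cup\partial E\qquad\mbox{and}\qquad N=\{\dist(\cdot,D)<3d\}.
\]
Any point of $N$ either lies in $F\sd E$ or is within distance $3d$ of $\partial E\cup\partial F$. Shadow sequences are critical, so Proposition~\ref{identification}(a) gives the key bound $|N|\le Cd$.

Every set $G$ satisfies
\[
|G\sd E|^2~\le~2|N|\,|(G\sd E)\cap N|+2|M|\,|(G\sd E)\setminus N| .
\]
Choose a smooth function $\eta\ge0$ that vanishes on $\{\dist(\cdot,D)\le2d\}$ and equals one outside $N$. By Proposition~\ref{lower}, condition (\ref{onesided}) holds for the function
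\[
h~=~\lambda-2\kappa\big(|N|+|M|\eta\big).
\]
Apply Theorem~\ref{erosion} to the set $F\cup E$, with the radius function $\rho=d\cdot w$. The resulting set $G$ satisfies $E\setminus G\subset\{\dist(\cdot,\partial E)\le d\}$. Hence $|E\setminus G|\le Cd$, and Proposition~\ref{lower} gives $J(G)\ge J(E)-Cd^2$.

For any $x\in(F\cup E)\setminus G$, the function $\eta$ vanishes on $\overline B_{\rho(x)}(x)$. At such points, formula (\ref{hrho}) reads
\[
b~=~\lambda-2\kappa|N|+d\,\cL w-c_Md\,w-d^3\frac{|\nabla w|^4}{w}.
\]
For large $j$ we therefore have $|b|\le|\lambda|+1$ and $h_\rho\ge\lambda+d\,\cL w-Cd$ there. Using $\cL w\ge-1$ on $E\setminus G$, we obtain
\[
J(F\cup E)-J(E)~\ge~\int_{(F\cup E)\setminus G}(h_\rho-\lambda)-Cd^2~\ge~d\int_{F\setminus E}\cL w-Cd^2 .
\]

The set $M\setminus\overline E$ is also an isoperimetric region, with mean curvature $-\lambda$ and singular set $Z$. The same argument for the complements gives
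\[
J(F\cap E)-J(E)~\ge~d\int_{E\setminus F}\cL w-Cd^2 .
\]
Adding, and using (\ref{submodular}) and $|F|=|E|$, we arrive at
\[
\frac1{d_j}\int_{F_j\sd E}\cL w~\le~C+\frac{P(F_j)-P(E)}{d_j^2}.
\]
In the limit, $Q\mu(Z)-1\le\int\cL w\,d\mu\le C$. Since $Q$ was arbitrary, $\mu(Z)=0$.
\finpf

As a first consequence, only finitely many directions can obstruct quadratic growth, just as for a smooth minimizer.

\begin{thm}[Quadratic growth up to finitely many functionals]\label{finite}
For any isoperimetric region $E$ in a closed connected Riemannian manifold, there are smooth functions $\phi_1,\dots,\phi_m$ and a constant $C$ such that all sets $F$ with $|F|=|E|$ satisfy
\[
|F\sd E|^2~\le~C\Big(P(F)-P(E)+\sum_{i=1}^m\Big(\int_F\phi_i-\int_E\phi_i\Big)^2\Big).
\]
\end{thm}

\pf
Let $(\phi_i)$ be a sequence of smooth functions dense in $C(M)$. If the result fails, then for each $j$ some set $G_j\in X$ violates the inequality with $m=C=j$. These sets have bounded perimeter and converge weakly to $E$, so $G_j\to E$ in $X$. They form a degenerate sequence, and the signed measures with densities $(1_{G_j}-1_E)/|G_j\sd E|$ tend weakly to zero. The same then holds for the shadow sequence from Proposition~\ref{shadows}. Thus $u=0$ in Proposition~\ref{linearization}, contradicting Theorem~\ref{noconcentration}.
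\finpf

\section{Almost every metric}\label{sec:generic}
In finite-dimensional optimization, quadratic growth typically holds after a linear perturbation of the objective \cite{dil}. We now perturb the metric in the same spirit.

Fix a smooth metric $g_0$ on $M$, and let $\cS$ be the Fr\'echet space of smooth fields of $g_0$-symmetric trace-free endomorphisms of $TM$. The formula $g_S=g_0(e^S\cdot,\cdot)$, for $S\in\cS$, parametrizes all smooth metrics having the same volume measure as $g_0$. By Moser's theorem \cite{moser}, every smooth metric arises in this way up to isometry and scaling. The space $X$ does not depend on $S$. We write $P_S$ for the perimeter in the metric $g_S$, and $I(S)$ for its minimum over $X$.

A Borel set ${\mathcal G}\subset\cS$ is {\em prevalent} \cite{hsy} if some compactly supported Borel probability measure on $\cS$ gives full measure to every translate of ${\mathcal G}$. Prevalent sets are dense and are stable under countable intersection. In finite dimensions they are exactly the Borel sets of full Lebesgue measure.

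\begin{thm}[Sharp isoperimetric stability in all dimensions]\label{generic}
For any closed connected manifold $(M,g_0)$ of dimension $n\ge2$ and any volume $v\in(0,|M|)$, there is a prevalent set of fields $S\in\cS$ with the following properties. The metric $g_S$ has a unique isoperimetric region of volume $v$, up to complementation when $2v=|M|$. Furthermore, there is a constant $C$ such that all sets $F$ of volume $v$ satisfy
\[
\alpha(F)^2~\le~C\big(P_S(F)-I(S)\big).
\]
\end{thm}

Before the proof, we isolate the property that almost every metric enjoys. Given $S,k\in\cS$, let $\dot g$ be the derivative of $g_{S+sk}$ at $s=0$. At each point of $M$, the map $k\mapsto\dot g$ is a linear isomorphism onto the symmetric bilinear forms that are trace-free for $g_S$. For $|s|\le1$ we have
\begin{equation}\label{taylor}
\big|P_{S+sk}(F)-P_S(F)-s\Pi_k(F)\big|\le Cs^2P_S(F),
\qquad\Pi_k(F)=-\frac12\int\dot g(\nu_F,\nu_F)\,d\sigma_F ,
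\end{equation}
where $\nu_F$ and $\sigma_F$ refer to $g_S$, and $C$ is independent of $F$. We call $S$ {\em regular for} $k$ if, for some constant $K$,
\[
I(S+sk)+I(S-sk)-2I(S)~\ge~-Ks^2\qquad\mbox{whenever }|s|\le1 .
\]

\begin{lem}[Regular metrics]\label{regular}
For any $k\in\cS$, the fields that are regular for $k$ form a Borel set, containing $S+tk$ for almost every $t\in\R$, whatever the field $S$. If $S$ is regular for $k$ and $E$ minimizes $P_S$ over $X$, then there is a constant $C$ such that all $F\in X$ with $P_S(F)\le I(S)+1$ satisfy
\[
|\Pi_k(F)-\Pi_k(E)|^2~\le~C\big(P_S(F)-I(S)\big).
\]
\end{lem}

\pf
The function $I$ is continuous, so the regular fields form a countable union of closed sets. On a bounded interval, $t\mapsto I(S+tk)$ is the infimum of the functions $t\mapsto P_{S+tk}(F)$ over sets $F$ of uniformly bounded perimeter. These functions have uniformly bounded second derivatives. Their infimum is therefore semiconcave, and so has a second-order expansion almost everywhere. This proves the first claim.

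For the second, let $\delta=P_S(F)-I(S)$. Use $F$ as a competitor for $I(S+sk)$ and $E$ as a competitor for $I(S-sk)$. Regularity and (\ref{taylor}) give
\[
\delta+s\big(\Pi_k(F)-\Pi_k(E)\big)~\ge~-Cs^2\qquad\mbox{whenever }|s|\le1 .
\]
Take $s=\pm\sqrt\delta$ if $\delta>0$, and let $s\to0$ from both sides if $\delta=0$.
\finpf

\noindent{\bf Proof of Theorem \ref{generic}.}
Fix a countable base of balls for the topology of $M$. Choose fields $k_1,k_2,\ldots\in\cS$ such that, for each ball $B$ in the base, the $k_i$ supported in $\overline B$ are $C^1$-dense among all fields in $\cS$ supported in $\overline B$. Let ${\mathcal G}$ be the Borel set of fields that are regular for every $k_i$.

Choose constants $c_i>0$ such that $\sum_ic_ik_i$ converges absolutely in every $C^m$ norm, and let $t_1,t_2,\ldots$ be independent and uniformly distributed on $[-1,1]$. The law of $\sum_it_ic_ik_i$ has compact support. For any $S\in\cS$, Lemma~\ref{regular} and Fubini's theorem show that $S+\sum_it_ic_ik_i$ lies in ${\mathcal G}$ almost surely. Thus ${\mathcal G}$ is prevalent. From now on we fix $S\in{\mathcal G}$ and work with the metric $g=g_S$.

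Consider two minimizers $E$ and $E'$. Lemma~\ref{regular} gives $\Pi_k(E)=\Pi_k(E')$ for each $k=k_i$, and hence, by density and a partition of unity, for all $k\in\cS$. The trace-free parts of the tensor-valued measures $(\nu_E\otimes\nu_E)\sigma_E$ and $(\nu_{E'}\otimes\nu_{E'})\sigma_{E'}$ therefore agree. Taking total variations shows $\sigma_E=\sigma_{E'}$, so the two reduced boundaries agree up to an ${\mathcal H}^{n-1}$-null set. Hence $E\sd E'$ has zero perimeter. Since $M$ is connected, $E'$ is either $E$ or its complement.

Now suppose that the quadratic inequality fails. There are then sets $G_j\in X$ with $P(G_j)-I(S)<\alpha(G_j)^2/j$. A subsequence converges to a minimizer $E$. There are at most two minimizers, so eventually $\alpha(G_j)=|G_j\sd E|$, and the subsequence is degenerate. Propositions \ref{shadows} and \ref{linearization} provide a shadow sequence $(F_j)$ with limiting height function $u$. By Theorem~\ref{noconcentration}, we have $u(x)\ne0$ at some point $x\in\Sigma$.

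Choose a ball $B$ from the base that contains $x$. Take it so small that, near $\overline B$, the signed distance $\varrho$ to $\partial E$ is smooth and the boundaries $\partial F_j$ are eventually graphs. For any $k\in\cS$ supported in $\overline B$, the quantity $\Pi_k(F_j)$ is the integral over a compact part of $\Sigma$ of a smooth function of position, $u_j$ and $\nabla u_j$. Since $u_j/d_j\to u$ in $C^1$ there, the limit
\[
\ell(k)~=~\lim_j\frac{\Pi_k(F_j)-\Pi_k(E)}{d_j}
\]
exists, is linear in $k$, and satisfies $|\ell(k)|\le C\|k\|_{C^1}$. Because $P(F_j)-P(E)=o(d_j^2)$, Lemma~\ref{regular} shows $\ell(k_i)=0$ for every $k_i$ supported in $\overline B$. Hence $\ell$ vanishes identically.

Finally, for any smooth function $\chi$ supported in $B$, choose the field $k$ corresponding to the trace-free form
\[
\dot g~=~\chi\varrho\,(g-n\,d\varrho\otimes d\varrho).
\]
Then $\Pi_k(E)=0$, and $\varrho=u_j$ on the graph, so
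\[
0~=~\ell(k)~=~\lim_j\frac1{2d_j}\int\chi\varrho\,\big(n\ip{\nabla\varrho}{\nu_{F_j}}^2-1\big)\,d\sigma_{F_j}~=~\frac{n-1}{2}\int_\Sigma\chi u\,d\sigma_E .
\]
Since $\chi$ was arbitrary, this contradicts $u(x)\ne0$.
\finpf

\end{document}
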